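\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\mathcal R^+}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\cp}{\mathbb{C}P^2}
\newcommand{\cpb}{\overline{\mathbb{C}P}{}^2}
\newcommand{\sss}{S^2\times S^2}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Gr}{Gr}
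\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Lk}{Lk}

\title[Moduli of positive scalar curvature metrics in dimension four]{Infinitely generated homotopy groups of moduli spaces of positive scalar curvature metrics in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli space of positive scalar curvature metrics on a closed simply connected $4$-manifold can have homotopy groups of infinite rank. For $3\cp\cs 12\cpb$ there is a $\Z^\infty$ summand in every degree $k\geq 2$. For $p\cp\cs q\cpb$ with $p\geq 3$ and $q\geq p+9$ there is one in infinitely many degrees. This holds for the homotopy quotient by the diffeomorphism group, for the observer moduli space, and for the Teichm\"uller space.

The families come from the commutator recursion of Auckly and Ruberman, carried out inside the moduli space. They are detected by the way their periods link walls that the period of a positive scalar curvature metric must avoid.
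\end{abstract}

\maketitle

\section{Introduction}

Since the work of Hitchin~\cite{hitchin}, it has been known that the space $\Rp(X)$ of metrics of positive scalar curvature (PSC) on a closed manifold of high dimension can have complicated topology. The same is true of the moduli spaces, in which metrics that differ by a diffeomorphism are identified, although their higher homotopy groups were reached much later~\cite{BHSW,HSS}. In dimension three, $\Rp(X)$ is empty or contractible~\cite{BK}. In dimension four, gauge theory shows that $\Rp(X)$ can be very large, but it has said little about the moduli spaces. The usual way to make a family of PSC metrics is to pull back one metric by a family of diffeomorphisms, and such a family is trivial in the moduli space. In particular, it has remained open whether the higher homotopy groups of the PSC moduli space of a simply connected $4$-manifold are finitely generated. In this paper we show that they need not be, and that on one manifold they can all have infinite rank.

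Because $\Diff(X)$ does not act freely on metrics, several versions of the moduli space are in use. The first is the homotopy quotient $\M(X)=\Rp(X)\hq\Diff(X)$, which classifies $X$-bundles with a fiberwise PSC metric. The second is the \emph{observer moduli space} $\Rp(X)/\Diff_x(X)$, where $\Diff_x(X)$ fixes a point $x$ and acts trivially on $T_xX$. The third is the \emph{Teichm\"uller space} $\Rp(X)/\Diff^0(X)$, where $\Diff^0(X)$ is the identity component. Our main result applies to all three.

\begin{theorem}\label{T:main}
Let $X=p\cp\cs q\cpb$ with $p\geq 3$ and $q\geq p+9$. There is a PSC metric on $X$ such that, with this metric as basepoint, the following groups have $\Z^\infty$ summands for all $k\geq 2$ with $k\equiv 1 \pmod{p-2}$:
\begin{enumerate}
\item $\pi_k(\M(X))$;
\item $\pi_k(\Rp(X)/\Diff_x(X))$;
\item $\pi_k(\Rp(X)/\mathcal G)$, for any group $\Diff^0(X)\subset\mathcal G\subset\Diff(X)$ whose image in the automorphism group of $H_2(X)$ is torsion-free.
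\end{enumerate}
In particular, for $X=3\cp\cs 12\cpb$ this holds for every $k\geq 2$.
\end{theorem}

All of these classes come from a single map. Write $\bS$ for the wedge of countably infinitely many spheres of dimension $p-1$, and $\widetilde\M(X)$ for the universal cover of the component of $\M(X)$ containing the basepoint.

\begin{theorem}\label{T:wedge}
For $X$ as in Theorem~\ref{T:main}, there are an odd integer $d$ and maps
\[
\bS\longrightarrow\widetilde\M(X)\longrightarrow\bS
\]
whose composition is homotopic to a wedge of maps of degree $d$.
\end{theorem}

The closest earlier result is due to Botvinnik and Watanabe~\cite{BW}. They found non-trivial rational homotopy classes in PSC moduli spaces in dimension four by putting fiberwise PSC metrics on Watanabe's disk bundles. Their classes are indexed by trivalent graphs, and span a finite-dimensional space in each degree. Disconnected moduli spaces are known for some non-simply connected $4$-manifolds~\cite{Ru2,MRS}. More is known about $\Rp(X)$ itself. Ruberman~\cite{Ru2} showed that it can have infinitely many components, Konno~\cite{Ko} obstructed fiberwise PSC metrics over higher-dimensional bases, and Auckly and Ruberman~\cite{AR} found $\Z^\infty$ summands in a finite range of its homotopy groups. Most recently, Kang, Park and Taniguchi~\cite{KPT} showed that $\Rp(S^4)$ is disconnected and has non-zero homotopy groups in infinitely many degrees.

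Our construction takes its plan from~\cite{AR}, although the families in that paper lie in orbits of $\Diff(X)$ and, as its authors note, do not bear on moduli spaces. Auckly and Ruberman start with a $k$-sphere of diffeomorphisms that contracts after one connected sum with $\sss$. Taking the commutator of the contraction with reflections of $\sss$ gives them a $(k+1)$-sphere. A suspension theorem computes the Seiberg--Witten invariants of the new sphere mod $2$, and a finiteness lemma turns this into infinite rank over $\Z$. The first step of the recursion goes back to Ruberman~\cite{Ru1}. We run this recursion on spheres of PSC manifolds. To do so, we have to replace both the invariant and the source of the contractions.

The invariant comes from Hodge theory. The \emph{period} of a metric is its space of self-dual harmonic $2$-forms, a maximal positive subspace of $H^2(X;\R)$. If $c$ is characteristic and $c^2>\sigma(X)$, then the Lichnerowicz argument shows that the period of a PSC metric is not orthogonal to $c$. When $c^2<0$ this excludes a wall of codimension $b^+(X)$, and a sphere in the moduli space can link that wall. Unlike a count of solutions, the period map remembers unstable information. There are infinitely many pairwise disjoint walls, and their complement is a wedge of spheres, so that Whitehead products are detected too. These walls are familiar when $b^+=1$ from the work of Friedman and Morgan~\cite{FM}. They underlie results on diffeomorphisms when $b^+=2$~\cite{Ba2,BT,Qiu}, and Baraglia~\cite{Ba1} used spheres linking analogous walls for Einstein metrics on the $K3$ surface.

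The contractions in~\cite{AR} come from stable isotopies of embedded $2$-spheres~\cite{AKMR,AKMRS}. These concern submanifolds of codimension two, where the PSC surgery theorem does not apply. We use only isotopies of circles. Pushing a surgery circle around a loop gives one of Wall's diffeomorphisms~\cite{Wall}. We lift these to loops in the moduli space and show that the lifts satisfy the Steinberg relations. This gives the first contraction. In higher degrees we show that the obstructions lie in a finitely generated group, so that they can be cancelled among infinitely many translates of one sphere.

\begin{remark}\label{R:main}
\leavevmode
\begin{enumerate}
\item The basepoint can be the connected sum of any PSC metric on $\cp\cs(q-p+1)\cpb$ with $p-1$ copies of the standard $\sss$.
\item In item (3) of Theorem~\ref{T:main} one can take for $\mathcal G$ the finite-index subgroup acting trivially on $H_2(X;\Z/3)$. The full orbit space $\Rp(X)/\Diff(X)$ is the quotient of $\Rp(X)/\mathcal G$ by a finite group. We make no claim about its homotopy groups.
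\end{enumerate}
\end{remark}

Theorem~\ref{T:wedge} also gives information about products, torsion and homology.

\begin{corollary}\label{C:more}
Let $X$ be as in Theorem~\ref{T:main}.
\begin{enumerate}
\item Under the Whitehead product, $\pi_*(\widetilde\M(X))\otimes\Q$ contains a free graded Lie algebra on infinitely many generators. In particular, $\widetilde\M(X)$ is not an H-space.
\item If $p=3$, then $\pi_k(\M(X))$ contains $(\Z/2)^\infty$ for every $k\geq 4$.
\item The group $H_{p-1}(\Rp(X)/\Diff^0(X))$ has a $\Z^\infty$ summand.
\end{enumerate}
\end{corollary}

Theorem~\ref{T:wedge} is proved in Section~\ref{S:calculation}. Theorem~\ref{T:main} and Corollary~\ref{C:more} are deduced from it in Section~\ref{S:consequences}.

\medskip\noindent
\textbf{Conventions:} Manifolds are smooth and oriented, and diffeomorphisms preserve orientation. We identify $H_2$ and $H^2$ of a closed $4$-manifold by Poincar\'e duality. A class is \emph{even} if its square is even. The group $\Z^\infty$ is free abelian of countably infinite rank.

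\section{Invariants of families}\label{S:invariants}

\subsection{Moduli spaces and gluing}
A \emph{block} is a compact connected $4$-manifold $W$ with a chosen PSC metric and a collared boundary, possibly empty. Each boundary component is identified with $S^3$ or $S^1\times S^2$, and on the collar the metric is the product of an interval with the standard metric. Let $\Rp(W)$ be the space of PSC metrics that agree with this one on the collar, and let $\Diff(W)$ be the group of diffeomorphisms that fix the collar pointwise. Put
\[
\M(W)=\Rp(W)\hq\Diff(W),\qquad G(W)=\pi_1(\M(W)).
\]
The homotopy quotient is formed with the bar construction, and is based at the chosen metric.

Gluing two blocks along a boundary component gives an associative operation
\begin{equation}\label{E:glue}
\M(W)\times\M(W')\longrightarrow\M(W\cup W').
\end{equation}
We often use the same letter for a homotopy class and for its image in a larger block. Since the domain of \eqref{E:glue} is a product, the image of $G(W')$ commutes with the image of $G(W)$, and it acts trivially on the image of $\pi_k(\M(W))$. We refer to these two facts by the words \emph{disjoint support}.

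Recall that a torpedo metric on a disk is a rotationally symmetric metric of non-negative curvature that is round near the center and cylindrical near the boundary. In dimensions at least three it has positive scalar curvature. Products of round and torpedo metrics give three blocks,
\[
D=D^4,\qquad T=S^1\times D^3,\qquad S=D^2\times S^2 .
\]

A block is \emph{punctured} if it is simply connected and all of its boundary components are $3$-spheres; closed blocks are allowed. For such a block, $\Lambda_W=H_2(W)$ is a unimodular lattice. The \emph{marked moduli space} is
\[
\T(W)=\bigl(\Rp(W)\times O(\Lambda_W)\bigr)\hq\Diff(W),\qquad f\cdot(g,\mu)=(f_*g,\mu f_*^{-1}).
\]
It is a principal $O(\Lambda_W)$-covering of $\M(W)$, not necessarily connected. Its basepoint $*$ has $\mu=1$. An element $u\in G(W)$ is represented by a diffeomorphism $f$ and a path of PSC metrics from the chosen metric $g$ to $f_*g$. We write $u_*=f_*\in O(\Lambda_W)$. The lift of $u$ that starts at $*$ ends at $u_*\cdot *$. For punctured blocks, \eqref{E:glue} lifts to a map of marked moduli spaces, written $(\xi,\xi')\mapsto\xi\cup\xi'$.

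\subsection{Periods and walls}
Let $\Gr(\Lambda)$ be the space of maximal positive definite subspaces of $\Lambda\otimes\R$. A metric on a punctured block $W$ extends to the closed manifold obtained by capping each boundary component with $D$. Applying the marking $\mu$ to the space of self-dual harmonic forms of that closed manifold defines the \emph{period map}
\[
\Pi\colon\T(W)\longrightarrow\Gr(\Lambda_W).
\]
It is continuous and $O(\Lambda_W)$-equivariant.

\begin{definition}
A \emph{wall class} is a characteristic element $c\in\Lambda$ with $\sigma(\Lambda)<c^2<0$. Its \emph{wall} is $\W_c=\{P\in\Gr(\Lambda)\mid P\perp c\}$.
\end{definition}

The next fact is well known; see Gursky and LeBrun~\cite{GuL} for a quantitative version.

\begin{proposition}\label{P:avoid}
The image of $\Pi$ is disjoint from $\W_c$ for every wall class $c$.
\end{proposition}

\begin{proof}
Suppose that the period of a PSC metric is orthogonal to $c$. Then the harmonic representative of $c$ is anti-self-dual. So the $\mathrm{Spin}^c$ structure with first Chern class $c$ has a connection $A$ with $F_A^+=0$. On positive spinors the Weitzenb\"ock formula becomes $D_A^*D_A=\nabla_A^*\nabla_A+\frac14\mathrm{scal}$, and hence $D_A$ is injective. Its index $(c^2-\sigma)/8$ is then at most zero, which is a contradiction.
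\end{proof}

\subsection{Linking numbers}\label{s:linking}
Fix an oriented subspace $V\in\Gr(\Lambda)$. Taking graphs identifies $\Gr(\Lambda)$ with the convex open set of linear maps $\psi\colon V\to V^\perp$ of norm less than one. For a wall class $c$, define
\[
\lambda_c\colon\Gr(\Lambda)\to V^*,\qquad \lambda_c(\psi)(v)=c\cdot(v+\psi(v)).
\]
This map is affine, and its linear part is onto because $c\notin V$. Its zero set is $\W_c$, which is non-empty because $c^2<0$. Thus $\W_c$ is a closed, convex submanifold of codimension $b^+(\Lambda)$.

\begin{definition}
Let $W$ be a punctured block with $b^+(W)=k+1$, where $k\geq0$. For a map $\alpha\colon S^k\to\T(W)$ and a wall class $c$, let $\lk_c(\alpha)\in\Z$ be the degree, in reduced homology, of
\[
\lambda_c\circ\Pi\circ\alpha\colon S^k\longrightarrow V^*\setminus\{0\}.
\]
\end{definition}

Equivalently, $\lk_c(\alpha)$ is the intersection number of $\W_c$ with any ball bounded by $\Pi\circ\alpha$. So up to sign it does not depend on $V$, and
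\begin{equation}\label{E:equivariant}
\lk_{\gamma c}(\gamma\alpha)=\pm\lk_c(\alpha)\qquad\text{for }\gamma\in O(\Lambda_W).
\end{equation}
For $k\geq2$ it defines a homomorphism on $\pi_k(\T(W))=\pi_k(\M(W))$.

\begin{lemma}\label{L:finite}
A compact subset of $\Gr(\Lambda)$ meets only finitely many walls. Consequently, for each $\alpha$ there are only finitely many $c$ with $\lk_c(\alpha)\neq0$.
\end{lemma}

\begin{proof}
Changing the sign of the form on $P^\perp$ gives a Euclidean norm $\|\cdot\|_P$. For $P$ in a compact set, these norms are uniformly equivalent. If $P\in\W_c$, then $\|c\|_P^2=-c^2<|\sigma(\Lambda)|$, so $c$ lies in a bounded subset of the lattice. The second statement follows by applying the first to a ball bounded by $\Pi\circ\alpha$.
\end{proof}

\section{Loops in the moduli space}\label{S:loops}

In this section we lift Wall's diffeomorphisms to the moduli space. The goal is Proposition~\ref{P:move}, which moves certain loops from one $\sss$ summand to another.

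\subsection{The surgery fibration}
We use the parameterized form of the Gromov--Lawson theorem~\cite{GL}, due to Chernysh~\cite{Ch} and Walsh~\cite{Walsh}. See~\cite{EF} for a complete proof, and~\cite[Section 2]{BERW} for the formulation with boundary. It says that requiring a PSC metric to be the product of a fixed metric and a torpedo metric, on a trivialized tubular neighborhood of a closed submanifold of codimension at least three, does not change the weak homotopy type of the space of PSC metrics. For a point or a circle in a $4$-manifold, it reads as follows.

\begin{theorem}\label{T:surgery}
Let $C$ be $D$ or $T$, glued to a boundary component of a block $W$. Then $\Rp(W)\to\Rp(W\cup C)$ is a weak homotopy equivalence.
\end{theorem}

It follows that $\M(W)\simeq\Rp(W\cup C)\hq\Diff(W)$, which fibers over $\M(W\cup C)$ with fiber $\Diff(W\cup C)/\Diff(W)$. By isotopy extension, this fiber is weakly equivalent to a union of components of the space of orientation-preserving embeddings of $C$ in the interior of $W\cup C$. So for $k\geq 1$ there is an exact sequence
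\begin{equation}\label{E:exact}
\pi_k(\Emb(C,W\cup C))\longrightarrow\pi_k(\M(W))\longrightarrow\pi_k(\M(W\cup C)).
\end{equation}
It is natural for gluing further blocks to the other boundary components of $W$. When $k=1$, the first map is $G(W)$-equivariant. Here $G(W)$ acts on itself by conjugation, and on embeddings by composition with the underlying diffeomorphism. We call the image of a loop of embeddings its \emph{push}. When $C=D$ the fiber is connected, so $G(W)\to G(W\cup D)$ is onto.

The core circle of a loop of embeddings of $T$ sweeps out a $2$-dimensional homology class.

\begin{lemma}\label{L:circles}
Let $M$ be a compact simply connected $4$-manifold, and choose any basepoint in $\Emb(T,M)$.
\begin{enumerate}
\item The image of the sweeping homomorphism $\pi_1(\Emb(T,M))\to H_2(M)$ is the subgroup of even classes.
\item If $M$ is not spin and $\partial M$ is a union of spheres, then this homomorphism is injective.
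\item The groups $\pi_k(\Emb(T,M))$ are finitely generated for $k\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction to the core is a fibration over $\Emb(S^1,M)$. Its fiber is equivalent to the space of normal framings, that is, to the free loop space of $SO(3)$. The homotopy groups of this fiber are finitely generated, and its fundamental group is generated by one full rotation of the framing.

Every class $y\in H_2(M)=\pi_2(M)$ is swept out by a loop of maps of the circle, and by general position these maps can be taken to be embeddings. The loop can be framed exactly when the resulting normal bundle over the torus is trivial. This means that $w_2(y)=0$, which proves (1).

For a closed simply connected $4$-manifold, Kosanovi\'c~\cite{Kos} proved that $\pi_1(\Emb(S^1,M))\cong H_2(M)$. The sweeping map on this group is onto, and so it is an isomorphism. By general position, removing open balls from $M$ changes neither group. To prove (2), it remains to contract the rotation of the framing. We may assume that the circle is a planar circle in a $4$-ball. The rotation is then induced by a loop of rotations of the ball. This loop contracts in $\Emb(D^4,M)$, because the oriented frame bundle of a simply connected non-spin manifold is simply connected.

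Item (3) is a standard consequence of embedding calculus. The codimension is three, so the Taylor tower of $\Emb(S^1,M)$ converges, with connectivities that tend to infinity~\cite{GW,GK}. Its first stage is the free loop space of the unit tangent bundle of $M$. Each later layer is a relative section space over a finite complex, with fiber the total homotopy fiber of a cube of ordered configuration spaces of $M$~\cite{Weiss}. The unit tangent bundle and the configuration spaces are simply connected and of finite type. Hence each stage of the tower has finitely generated homotopy groups in degrees $k\geq2$.
\end{proof}

\subsection{Pushing a circle}
The double $S\cup S$ is $\sss$ with a product metric, which is isotopic through PSC product metrics to the product of round metrics. Using Theorem~\ref{T:surgery}, deform the metric on the interior of the first copy of $S$ so that it contains a copy of $D$. Let $K$ be the complementary block in that copy of $S$, and set
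\[
H=K\cup S.
\]
Thus $H$ is a punctured $\sss$, while $K\cup T$ is diffeomorphic to a $4$-ball. The lattice $\Lambda_H$ has a basis $a,b$ with $a^2=b^2=0$ and $a\cdot b=1$, where $a$ is the class of $\{\mathrm{pt}\}\times S^2\subset S$.

Two isometries of the round product are the exchange of the factors and the product of two reflections. Since $G(H)\to G(H\cup D)$ is onto, there are elements $\kappa,\rho\in G(H)$ with
\[
\kappa_*a=b,\quad\kappa_*b=a,\qquad\rho_*=-1.
\]
We fix them once and for all.

Let $W$ be a non-spin punctured block, and attach $H$ to one of its boundary spheres. The manifold $W\cup K\cup T$ is $W$ with that sphere capped off. By Lemma~\ref{L:circles}, an even class $y\in\Lambda_W$ determines a loop of embeddings of $T$ in it, uniquely up to homotopy. Let $\tilde e(y)\in G(W\cup K)$ be the push of this loop. Define elements of $G(W\cup H)$ by
\[
e(a,y)=\text{the image of }\tilde e(y),\qquad e(b,y)=\kappa\,e(a,y)\,\kappa^{-1}.
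\]
By the naturality of \eqref{E:exact}, these definitions are compatible with enlarging $W$.

\begin{lemma}\label{L:push}
Let $v$ be $a$ or $b$. With a suitable sign convention for sweeping, the following hold.
\begin{enumerate}
\item $e(v,y+y')=e(v,y)\,e(v,y')$.
\item $u\,e(v,y)\,u^{-1}=e(v,u_*y)$ for $u\in G(W)$.
\item $e(v,y)_*z=z+(v\cdot z)\,y-(y\cdot z)\,v-\tfrac12y^2\,(v\cdot z)\,v$ for $z\in\Lambda_{W\cup H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By disjoint support, $\kappa$ commutes with $G(W)$, so it is enough to treat $v=a$. Items (1) and (2) say that the first map in \eqref{E:exact} is an equivariant homomorphism.

Item (3) is Wall's calculation~\cite{Wall}. The diffeomorphism $f$ underlying $\tilde e(y)$ is the end of an isotopy of $W\cup K\cup T$ that carries $T$ around the loop. So $f_*a=a$, and $f_*z\equiv z$ modulo $a$ for $z\in\Lambda_W$. The class $b$ is the union of a disk in $S$ and a disk $\Delta$ in $K$. In $W\cup K\cup T$, the cycle $f(\Delta)-\Delta$ is homologous to the trace of $\partial\Delta$ under the isotopy. Hence $f_*b\equiv b+y$ modulo $a$; this fixes the sign convention. There is only one isometry with these properties, and it is given by the stated formula.
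\end{proof}

\subsection{Changing the summand}
Let $A$ be a non-spin punctured block. Attach two copies $H_i=K_i\cup S_i$ of $H$, with classes $a_i,b_i$ for $i=1,2$. We may apply the preceding construction to $H_1$ with $W=A\cup H_2$, and to $H_2$ with $W=A\cup H_1$. The following relation connects the two.

\begin{lemma}\label{L:symmetric}
For $v_1\in\{a_1,b_1\}$ and $v_2\in\{a_2,b_2\}$, we have $e(v_2,v_1)=e(v_1,-v_2)$ in $G(A\cup H_1\cup H_2)$.
\end{lemma}

\begin{proof}
Let $U=A\cup K_1\cup K_2$, and write $T_i$ for a copy of $T$ attached to $K_i$. The manifold $U\cup T_2$ is simply connected and carries the class $a_1$. By Lemma~\ref{L:circles}(1), some loop of embeddings of $T_2$ in $U\cup T_2$ sweeps out $a_1$. Let $u\in G(U)$ be its push. By naturality, $u$ maps to $e(a_2,a_1)$ in $G(U\cup S_1\cup S_2)$.

The class $a_1$ vanishes in $U\cup T_1\cup T_2$. By Lemma~\ref{L:circles}(2), our loop contracts there, so $u$ maps to the identity in $G(U\cup T_1)$. By the exactness of \eqref{E:exact}, $u$ is therefore also the push of a loop of embeddings of $T_1$ in $U\cup T_1$. It follows that
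\[
e(a_2,a_1)=e(a_1,y)\quad\text{for some even }y\in\Lambda_{A\cup H_2}.
\]
Applying both sides to $b_1$ and using Lemma~\ref{L:push}(3) gives $y=-a_2$. The other three cases follow by conjugating with $\kappa_1$ and $\kappa_2$ and using Lemma~\ref{L:push}(2).
\end{proof}

\begin{proposition}\label{P:move}
Let $\varphi_1\in G(A\cup H_1)$ be a product of elements $e(a_1,y)$ and $e(b_1,y)$, with each $y$ an even class in $\Lambda_A$. Let $\varphi_2\in G(A\cup H_2)$ be the same product formed with $a_2$ and $b_2$. If $(\varphi_1)_*$ fixes $a_1$ and $b_1$, then $\varphi_1=\varphi_2$ in $G(A\cup H_1\cup H_2)$.
\end{proposition}

\begin{proof}
We follow the usual calculation with Weyl elements in a Steinberg group~\cite{St}. Using Lemma~\ref{L:symmetric}, put
\[
\tau=e(a_1,b_2)=e(b_2,-a_1),\qquad\tau'=e(b_1,a_2)=e(a_2,-b_1),\qquad\nu=\tau\tau'\tau.
\]
The second expressions for $\tau$ and $\tau'$, together with Lemma~\ref{L:push}(2), show that $\varphi_1$ commutes with $\nu$. So it suffices to show that conjugation by $\nu$ takes $e(a_1,y)$ to $e(a_2,y)$ and $e(b_1,y)$ to $e(b_2,y)$.

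Write $y^2=2r$ and $u_i=e(a_i,y)\in G(A\cup H_i)$. By Lemma~\ref{L:push}(3), we have $(u_i)_*b_i=b_i+y-ra_i$ and $(u_1)_*y=y-2ra_1$. Lemmas~\ref{L:push} and~\ref{L:symmetric} now give
\begin{align*}
\tau'u_1\tau'^{-1}&=e(a_2,-b_1)\,\bigl(u_1\,e(a_2,b_1)\,u_1^{-1}\bigr)\,u_1=e(a_2,y-ra_1)\,u_1,\\
\tau^{-1}u_2\tau&=e(a_1,-b_2)\,\bigl(u_2\,e(a_1,b_2)\,u_2^{-1}\bigr)\,u_2=e(a_1,y-ra_2)\,u_2\\
&=e(a_2,ra_1)\,u_1u_2=e(a_2,ra_1)\,e(a_2,y-2ra_1)\,u_1.
\end{align*}
The two results are equal, so $\tau\tau'$ conjugates $u_1$ to $u_2$. Since $\tau=e(a_1,b_2)$ commutes with $u_1$, the element $\nu$ does the same.

Exchanging the letters $a$ and $b$ exchanges $\tau$ and $\tau'$. The same calculation therefore shows that $\tau'\tau$ conjugates $e(b_1,y)$ to $e(b_2,y)$. Since $\tau=e(b_2,-a_1)$ commutes with $e(b_2,y)$, so does $\nu$.
\end{proof}

\section{Spherical families of metrics}\label{S:families}

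\subsection{Commutators and spheres}\label{s:commutator}
Let $W$ be a punctured block with $H$ attached to a boundary sphere. Write
\[
s\colon\T(W)\to\T(W\cup H),\qquad s(\xi)=\xi\cup *
\]
for the stabilization map. A \emph{stable contraction} of $\alpha\colon S^k\to\T(W)$ is an extension $F\colon D^{k+1}\to\T(W\cup H)$ of $s\circ\alpha$. Let $R$ be the isometry $1\oplus(-1)$ of $\Lambda_W\oplus\Lambda_H$. Lift $\rho$ to a path $\rho(t)$ in $\T(H)$ that starts at $*$. Then $\xi\cup\rho(t)$ is a path from $s(\xi)$ to $R\,s(\xi)$. The following is the form that the commutator construction of~\cite{AR} takes in the moduli space.

\begin{definition}\label{D:commutator}
Given a stable contraction $F$ of $\alpha$, define
\[
[F,\rho]\colon S^{k+1}=\partial(D^{k+1}\times[0,1])\longrightarrow\T(W\cup H)
\]
by sending $(z,0)$ to $F(z)$, sending $(z,1)$ to $R\,F(z)$, and sending $(z,t)$ to $\alpha(z)\cup\rho(t)$ for $z\in S^k$.
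\end{definition}

If $\alpha$ is based, then so is $[F,\rho]$.

\subsection{Building blocks}\label{s:blocks}
Fix $p$ and $q$ as in Theorem~\ref{T:main}, and put $m=p-1\geq2$ and $n=q-m\geq10$. Choose a PSC metric on $\cp\cs n\cpb$ that contains $m$ disjoint copies of $D$, and let $A$ be their complement. Attach copies of $H$ one at a time to get
\[
W_0=A,\qquad W_k=A\cup H_1\cup\dots\cup H_k .
\]
Then $b^+(W_k)=k+1$. Since $A$ is not spin, the closed manifold $W_m$ is diffeomorphic to $X$~\cite{Wall}. Its metric is the basepoint in Theorem~\ref{T:main}.

Let $h,E_1,\dots,E_n$ be the standard basis of $\Lambda_A$, and set
\[
c'=3h-E_1-\dots-E_{10},\qquad c=c'-E_{11}-\dots-E_n,\qquad y_1=E_1+E_2,\qquad y_2=y_1+4c'.
\]
We have $c'^2=-1$ and $c'\cdot y_1=2$, so $y_1^2=y_2^2=-2$ and $y_1\cdot y_2=6$. Let $\theta=r_2r_1$, where $r_j(z)=z+(y_j\cdot z)y_j$ is the reflection in $y_j$, and put
\[
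c_i=\theta^ic\qquad(i\in\Z).
\]
Each $c_i$ is characteristic and has square $9-n=\sigma(A)+8<0$. So it is a wall class for every $W_k$.

\begin{lemma}\label{L:lattice}
\leavevmode
\begin{enumerate}
\item For every $k$, the walls $\W_{c_i}\subset\Gr(\Lambda_{W_k})$ are pairwise disjoint.
\item If $\omega\in\Lambda_A\otimes\R$ has $\omega^2>0$, then $c_i\cdot\omega$ has opposite signs for $i\gg0$ and $i\ll0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The plane spanned by $y_1$ and $y_2$ has signature $(1,1)$. It contains $c'$ and is orthogonal to $c-c'$. On this plane $\theta$ has determinant $1$ and trace $34$, so it has eigenvalues $\epsilon^{\pm1}$ with $\epsilon>1$. Write $c'=w_+-w_-$, where $w_\pm$ are corresponding eigenvectors. They are isotropic, and $c'^2=-1$ gives $w_+\cdot w_-=\frac12$. We have
\[
c_i=(c-c')+\epsilon^iw_+-\epsilon^{-i}w_- .
\]
The vectors $w_\pm$ lie in the same half of the light cone. So $w_\pm\cdot\omega$ are non-zero and have the same sign, which proves (2).

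For $i\neq j$ the formula gives
\[
c_i\cdot c_j=c^2+1-\tfrac12(\epsilon^{i-j}+\epsilon^{j-i})\leq c^2-16 .
\]
Thus $|c_i\cdot c_j|>|c^2|$. If $P$ lay on both walls, then $c_i$ and $c_j$ would violate the Cauchy--Schwarz inequality in the negative definite space $P^\perp$.
\end{proof}

For $j=1,2$, a direct calculation with Lemma~\ref{L:push}(3) shows that $e(a,y_j)\,e(b,-y_j)\,e(a,y_j)$ exchanges $a$ and $b$, and acts on $\Lambda_A$ by $r_j$. For $1\leq k\leq m$, define $\varphi_k\in G(A\cup H_k)$ by
\begin{equation}\label{E:phi}
\varphi_k=e(a_k,y_2)\,e(b_k,-y_2)\,e(a_k,y_2)\cdot e(a_k,y_1)\,e(b_k,-y_1)\,e(a_k,y_1).
\end{equation}
It acts by $\theta$ on $\Lambda_A$ and fixes $a_k$ and $b_k$. Proposition~\ref{P:move} gives
\begin{equation}\label{E:same}
\varphi_1=\varphi_k\quad\text{in }G(W_k).
\end{equation}

\subsection{Stable contractions}\label{s:contractions}
The recursion starts with the $0$-sphere
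\[
\alpha_0=\{*,\ \theta\cdot *\}\subset\T(W_0),
\]
which consists of one metric with two markings. The lift of $\varphi_1$ to $\T(W_1)$ is a stable contraction $F_0$ of $\alpha_0$. Set $\alpha_1=[F_0,\rho]$.

\begin{proposition}\label{P:first}
The loop $\alpha_1\colon S^1\to\T(W_1)$ has a stable contraction in $\T(W_2)$.
\end{proposition}

\begin{proof}
The projection of $\alpha_1$ to $\M(W_1)$ is $\varphi_1\rho_1\varphi_1^{-1}\rho_1^{-1}$, where $\rho_1$ is the copy of $\rho$ in $G(H_1)$. In $G(W_2)$ we can replace $\varphi_1$ by $\varphi_2$, by \eqref{E:same}. But $\varphi_2$ comes from $G(A\cup H_2)$, and so commutes with $\rho_1$ by disjoint support. The resulting null-homotopy lifts to the covering $\T(W_2)$.
\end{proof}

For $k\geq2$, make $\pi_k(\M(W_k))$ into a $\Z[t^{\pm1}]$-module by letting $t$ act as $\varphi_1\in G(W_k)$.

\begin{proposition}\label{P:higher}
Let $2\leq k<m$ and $\alpha\in\pi_k(\M(W_k))$. There is a polynomial $Q\in\Z[t^{\pm1}]$, non-zero mod $2$, such that $(1-t)Q\alpha$ has a stable contraction in $\T(W_{k+1})$.
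\end{proposition}

\begin{proof}
For $j=1,2$, consider the homomorphism
\[
o_j\colon\pi_k(\M(W_k))\to\pi_k(\M(W_k\cup K_{k+1})),\qquad o_j(\beta)=\tilde e(y_j)\cdot\beta-\beta .
\]
The push $\tilde e(y_j)$ becomes trivial when $T$ is attached to $K_{k+1}$, and hence so does $o_j(\beta)$. By \eqref{E:exact} and Lemma~\ref{L:circles}(3), the image of $o_j$ is finitely generated.

Let $J\subset\Z[t^{\pm1}]$ be the additive subgroup of those $Q$ with $o_1(Q\alpha)=o_2(Q\alpha)=0$. Then $\Z[t^{\pm1}]/J$ is a finitely generated abelian group, while $\Z[t^{\pm1}]/2$ is not. So $J$ contains an element $Q$ that is non-zero mod $2$.

Let $\beta$ be the image of $Q\alpha$ in $\pi_k(\M(W_{k+1}))$. By the choice of $Q$, it is fixed by $e(a_{k+1},y_1)$ and $e(a_{k+1},y_2)$. By disjoint support it is fixed by $\kappa_{k+1}$. These three elements generate a subgroup that contains $\varphi_{k+1}$, by \eqref{E:phi}. Using \eqref{E:same}, we see that the image of $(1-t)Q\alpha$ is
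\[
\beta-\varphi_1\cdot\beta=\beta-\varphi_{k+1}\cdot\beta=0.\qedhere
\]
\end{proof}

\section{Calculation of the invariants}\label{S:calculation}

The calculation rests on the behavior of periods under connected sum. Suppose that punctured blocks $W$ and $W'$ are glued along a sphere. Write $\xi\cup_\ell\xi'$ for the result of gluing with an extra cylinder $[0,\ell]\times S^3$ inserted. Since this can be done by stretching the collar, varying $\ell$ gives a homotopy of the gluing map. This homotopy commutes with changes of marking.

\begin{proposition}\label{P:glue}
As $\ell\to\infty$, the period $\Pi(\xi\cup_\ell\xi')$ converges to $\Pi(\xi)\oplus\Pi(\xi')$, uniformly on compact subsets of $\T(W)\times\T(W')$.
\end{proposition}

We prove this in Section~\ref{S:gluing}. It yields the counterpart, for linking numbers, of the Suspension Theorem of~\cite{AR}.

\begin{theorem}\label{T:suspension}
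Let $W$ be a punctured block with $b^+(W)=k+1$, and let $c\in\Lambda_W$ be a wall class. If $F$ is a stable contraction of $\alpha\colon S^k\to\T(W)$, then
\[
\lk_c([F,\rho])\equiv\lk_c(\alpha)\pmod2 .
\]
\end{theorem}

\begin{proof}
Choose $V\in\Gr(\Lambda_W)$, and use $V\oplus\R(a+b)$ as the reference subspace for $W\cup H$. The map $\lambda_c$ for $W\cup H$ then takes values in $V^*\oplus\R$. Let $r$ be the reflection in the last coordinate. Since $c$ is orthogonal to $\Lambda_H$, we have
\begin{equation}\label{E:lambda}
\lambda_c(P\oplus P')=(\lambda_c(P),0),\qquad\lambda_c\circ R=r\circ\lambda_c .
\end{equation}
Put $f=\lambda_c\circ\Pi\circ\alpha\colon S^k\to V^*\setminus\{0\}$.

Stretch the neck between $W$ and $H$ to length $\ell$ over $S^k\times[0,1]$, and add the track of this stretching to the two disks. This is a homotopy of $[F,\rho]$, after which the top disk is still the image of the bottom disk under $R$. By Proposition~\ref{P:glue} and \eqref{E:lambda}, for large $\ell$ the map $\lambda_c\circ\Pi$ on $S^k\times[0,1]$ is within $\frac12\min|f|$ of $(z,t)\mapsto(f(z),0)$. Deform it linearly to that map, and extend the deformation over the two disks symmetrically with respect to $r$. We conclude that $\pm\lk_c([F,\rho])$ is the degree of a cycle
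\[
\Phi-r\Phi\quad\text{in }(V^*\oplus\R)\setminus\{0\},
\]
where $\Phi$ is a disk with boundary $(f,0)$.

Let $\Phi_0$ be the cone on $(f,0)$ with vertex $(0,1)$. Then $\Phi_0-r\Phi_0$ is the suspension of $f$, and has degree $\pm\lk_c(\alpha)$. It differs from $\Phi-r\Phi$ by $Z-rZ$, where $Z=\Phi-\Phi_0$ is a cycle. Since $r$ has degree $-1$, this difference has degree $2\deg Z$.
\end{proof}

For a map $\alpha\colon S^k\to\T(W_k)$, collect the linking numbers with the walls of Section~\ref{s:blocks} into
\[
\Lk(\alpha)=\sum_{i\in\Z}\lk_{c_i}(\alpha)\,t^i\in(\Z/2)[t^{\pm1}].
\]
The sum is finite by Lemma~\ref{L:finite}. When $k\geq2$, the class $\varphi_1\cdot\alpha$ is freely homotopic in $\T(W_k)$ to the translate of $\alpha$ by $\theta\oplus 1$. So by \eqref{E:equivariant}, the map $\Lk$ is $\Z[t^{\pm1}]$-linear on $\pi_k(\M(W_k))$.

\begin{theorem}\label{T:spheres}
For $0\leq k\leq m$ there is a based map $\alpha_k\colon S^k\to\T(W_k)$ with $\Lk(\alpha_k)\neq0$.
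\end{theorem}

\begin{proof}
Let $\omega$ span the period of the basepoint of $\T(W_0)$. The periods of the two points of $\alpha_0$ are spanned by $\omega$ and $\theta\omega$, which lie in the same half of the positive cone. So $\lk_{c_i}(\alpha_0)$ is odd exactly when $c_i\cdot\omega$ and $c_i\cdot\theta\omega=c_{i-1}\cdot\omega$ have opposite signs. These numbers never vanish, by Proposition~\ref{P:avoid}. They change sign for some $i$, by Lemma~\ref{L:lattice}(2). Hence $\Lk(\alpha_0)\neq0$.

We have already defined $\alpha_1=[F_0,\rho]$. Proposition~\ref{P:first} provides a stable contraction $F_1$ of $\alpha_1$, and we set $\alpha_2=[F_1,\rho]$. Theorem~\ref{T:suspension} gives
\[
\Lk(\alpha_2)=\Lk(\alpha_1)=\Lk(\alpha_0).
\]

Now suppose that $\alpha_k$ has been constructed, with $2\leq k<m$. Choose $Q$ and a stable contraction $F_k$ of $(1-t)Q\alpha_k$ as in Proposition~\ref{P:higher}, and set $\alpha_{k+1}=[F_k,\rho]$. By Theorem~\ref{T:suspension},
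\[
\Lk(\alpha_{k+1})=(1-t)\,Q\,\Lk(\alpha_k).
\]
This is non-zero, because $(\Z/2)[t^{\pm1}]$ is an integral domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:wedge}]
Let $\alpha=\alpha_m\in\pi_{p-1}(\M(X))$. Choose $i_0$ so that $d=\lk_{c_{i_0}}(\alpha)$ is odd. By Lemma~\ref{L:finite}, there is an $N>0$ such that the integer $\lk_{c_i}(\alpha)$ is zero whenever $|i-i_0|\geq N$. For $j\in\Z$, put
\[
\W_j=\W_{c_{i_0+jN}},\qquad\beta_j=\pm t^{jN}\alpha .
\]
By \eqref{E:equivariant}, the signs can be chosen so that $\beta_j$ has linking number $d$ with $\W_j$, and it has linking number zero with $\W_{j'}$ for $j'\neq j$.

Let
\[
Y=\Gr(\Lambda_X)\setminus\bigcup_{j\in\Z}\W_j .
\]
The ambient manifold is contractible. By Section~\ref{s:linking} and Lemma~\ref{L:lattice}(1), the $\W_j$ form a locally finite family of disjoint, closed, contractible submanifolds of codimension $p\geq3$. So $Y$ is simply connected by general position. By excision and the Thom isomorphism, its reduced homology is concentrated in degree $p-1$, where the linking numbers identify it with $\bigoplus_j\Z$. The Hurewicz and Whitehead theorems give a homotopy equivalence $Y\simeq\bS$, under which the $j$th sphere is a meridian of $\W_j$.

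The classes $\beta_j$ define a map $\bS\to\widetilde\M(X)$. The space $\widetilde\M(X)$ covers the base component of $\T(X)$, so by Proposition~\ref{P:avoid} the period map sends it to $Y$. The composition $\bS\to Y\simeq\bS$ is multiplication by $d$ on $H_{p-1}=\pi_{p-1}$. It is therefore homotopic to a wedge of maps of degree $d$.
\end{proof}

\section{Consequences of the wedge theorem}\label{S:consequences}

The composition in Theorem~\ref{T:wedge} is a map of simply connected spaces that induces an isomorphism on homology with $\Z[1/d]$ coefficients. So it induces an isomorphism on $\pi_*\otimes\Z[1/d]$. By Hilton's theorem~\cite{Hilton}, $\pi_k(\bS)$ is a direct sum of groups $\pi_k(S^{w(p-2)+1})$, with one summand for each basic Whitehead product of weight $w\geq1$. There are infinitely many basic products of each weight.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $k=w(p-2)+1$ with $w\geq1$, and let $B$ be the quotient of $\pi_k(Y)$ by its torsion subgroup. By Hilton's theorem, $B\cong\Z^\infty$. A subgroup of $B$ of infinite rank is again isomorphic to $\Z^\infty$, and a surjection onto it splits. So in each case it suffices to find a homomorphism to $B$ whose image has infinite rank.

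For (1), use the homomorphism induced by the period map. Its image has infinite rank, because $\pi_k(\bS)\to\pi_k(\M(X))\to B$ is a rational isomorphism.

For (2), recall that $\Diff_x(X)$ acts freely on metrics, and that the observer moduli space is weakly equivalent to $\Rp(X)\hq\Diff_x(X)$; see~\cite{BHSW}. The latter fibers over $\M(X)$, with fiber the oriented frame bundle of $X$. The homotopy groups of the frame bundle are finitely generated. So the map from $\pi_k$ of the observer moduli space to $\pi_k(\M(X))$ has finitely generated cokernel, and its composition with the map to $B$ still has image of infinite rank.

For (3), let $\Gamma\subset O(\Lambda_X)$ be the image of $\mathcal G$, and let $\Gr^\circ\subset Y$ be the complement of all the walls. The group $O(\Lambda_X)$ preserves $\Gr^\circ$ and acts properly on it. As $\Gamma$ is torsion-free, $\Gr^\circ\to\Gr^\circ/\Gamma$ is a covering. The period map therefore induces
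\[
\pi_k(\Rp(X)/\mathcal G)\longrightarrow\pi_k(\Gr^\circ/\Gamma)\cong\pi_k(\Gr^\circ)\longrightarrow B .
\]
Since $\mathcal G$ contains $\Diff^0(X)$, the space $\Rp(X)\hq\mathcal G$ is a covering of $\M(X)$. Lift the map from $\bS$ to this covering and project it to $\Rp(X)/\mathcal G$. The resulting homomorphism $\pi_k(\bS)\to B$ is the same one as in (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:more}]
The rational homotopy Lie algebra of $\bS$ is free on the inclusions of the spheres, and it injects into that of $\widetilde\M(X)$. Whitehead products vanish in an H-space, so (1) follows.

If $p=3$ and $k\geq4$, then $\pi_k(\bS)$ has infinitely many summands $\pi_k(S^{k-1})\cong\Z/2$. Their sum injects into $\pi_k(\M(X))$ because $d$ is odd. This proves (2).

Finally, the map $\bS\to Y$ factors through $\Rp(X)/\Diff^0(X)$. So $H_{p-1}$ of this space maps onto a subgroup of infinite rank in $H_{p-1}(Y)\cong\Z^\infty$, which proves (3).
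\end{proof}

\section{Proof of the gluing formula for periods}\label{S:gluing}

Proposition~\ref{P:glue} is a standard fact about neck stretching. We include a proof because we need it for families.

\begin{proof}[Proof of Proposition~\ref{P:glue}]
On a closed Riemannian $4$-manifold, let $\|v\|$ be the least $L^2$ norm of a closed $2$-form representing the class $v$. This \emph{Hodge norm} is conformally invariant. It is the norm $\|\cdot\|_P$ from the proof of Lemma~\ref{L:finite}, where $P$ is the period, and $P$ depends continuously on it. So it suffices to compare Hodge norms.

Suppose that a closed $4$-manifold contains a region conformal to $[0,\ell]\times S^3$, with $\ell\geq1$, and that $\eta$ is a closed $2$-form. There is a subcylinder $Z$ of length one with $\|\eta\|_{L^2(Z)}^2\leq2\|\eta\|_{L^2}^2/\ell$. Since $H^2(Z;\R)=0$, we can write $\eta=d\zeta$ on $Z$, with $\|\zeta\|_{L^2(Z)}\leq C\|\eta\|_{L^2(Z)}$ in the product metric. Here and below, $C$ denotes a universal constant. Let $\chi$ be a fixed bump function on $Z$ that is equal to one on its middle third. Then $\eta-d(\chi\zeta)$ is cohomologous to $\eta$, it vanishes on the middle third of $Z$, and
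\begin{equation}\label{E:cut}
\|\eta-d(\chi\zeta)\|_{L^2}^2\leq(1+C/\ell)\,\|\eta\|_{L^2}^2 .
\end{equation}

Now choose metrics on $W$ and $W'$. Let $M$, $M'$ and $M_\ell$ be the closed manifolds obtained by capping off $W$, $W'$ and $W\cup_\ell W'$. Since $D$ is rotationally symmetric, the complement of its center is conformal to a half-infinite cylinder. So the part of $M_\ell$ consisting of the neck and everything on the side of $W$ embeds conformally in $M$, and similarly for $M'$.

Let $v\in H^2(M;\R)$ and $v'\in H^2(M';\R)$. Apply \eqref{E:cut} to the harmonic representative of $v+v'$ on $M_\ell$. The result is a sum of two closed forms with disjoint supports, which extend by zero to representatives of $v$ and $v'$. Hence
\[
\|v\|_M^2+\|v'\|_{M'}^2\leq(1+C/\ell)\,\|v+v'\|_{M_\ell}^2 .
\]
In the other direction, apply \eqref{E:cut} to the harmonic representatives of $v$ and $v'$, using the first $\ell/2$ units of each half-infinite cylinder. Discard the parts supported beyond the cuts, which are exact. The remaining forms have disjoint supports in $M_\ell$, so
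\[
\|v+v'\|_{M_\ell}^2\leq(1+C/\ell)\bigl(\|v\|_M^2+\|v'\|_{M'}^2\bigr).
\]
The constants do not depend on the metrics, and the proposition follows.
\end{proof}

\begin{remark}
Two questions are left open.
\begin{enumerate}
\item A characteristic class has $c^2\equiv\sigma\pmod 8$, so wall classes exist only when $\sigma\leq-9$. The bound $q\geq p+9$ is therefore the limit of the method. We do not know whether the conclusion of Theorem~\ref{T:main} holds for connected sums of copies of $\sss$.
\item Theorem~\ref{T:suspension} determines only the parity of $d$. If one could arrange that $d=1$, then $\bS$ would be a homotopy retract of $\widetilde\M(X)$.
\end{enumerate}
\end{remark}

\end{document}
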